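\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\makeatletter
\@addtoreset{section}{part}
\makeatother
\renewcommand\thepart{\arabic{part}}
\renewcommand\thesection{\thepart.\arabic{section}}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newenvironment{prf}{\trivlist\item[\hskip\labelsep{\bfseries Proof:}]}{\hfill$\blacksquare$\endtrivlist}
\newcommand\C{\mathbb C}
\newcommand\OO{\mathcal O}
\newcommand\GG{\mathcal G}
\newcommand\PP{\mathcal P}
\newcommand\YY{\mathcal Y}
\newcommand\ZZ{\mathcal Z}
\newcommand\BB{\mathbf B}
\newcommand\tp{^{\mathrm{top}}}
\begin{document}
\title{The Oka principle in higher gauge theory:\\ Holomorphic 2-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I categorify the Oka principle, replacing complex manifolds with higher complex Lie groupoids and complex Lie groups with complex Lie $n$-groups. The principal tool is a neighbourhood theorem: a holomorphic map from a Stein compact set to a smooth higher stack always factors through a single manifold that is smooth over the stack.

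The main theorem concerns a holomorphic bundle over a Stein manifold whose fibre is any smooth higher stack with the Runge property on convex sets. It says that every continuous section can be deformed to a holomorphic one, with approximation. Every complex Lie $n$-group has this Runge property. It follows that holomorphic principal 2-bundles, nonabelian gerbes, and their analogues in all higher degrees have the same classification over a Stein manifold as the topological ones. The theorems of Grauert on principal bundles and of Gromov and Forstneri\v c on sections, in their basic forms, are the uncategorified cases.
\end{abstract}

\tableofcontents

\part*{Introduction}

Transition functions describe a bundle, but they do not classify it. For ordinary principal bundles, the classification comes from two further theorems. Topological bundles correspond to homotopy classes of maps to a classifying space; and, by Grauert's theorem \cite{Gra,Car}, holomorphic bundles over a Stein manifold correspond to topological ones. The second theorem is the model case of the \emph{Oka principle}. Gromov \cite{Gro} extended it to sections of bundles with elliptic fibres. Forstneri\v c \cite{For06} then found the exact condition on the fibre, which is Runge approximation on convex sets.

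Bartels \cite{Bar} categorified the first step. He defined 2-bundles, with a 2-space as fibre and a coherent 2-group as structure group, in a way that applies to complex manifolds as well as to smooth ones. He showed that they are described by 2-transitions and identified them with nonabelian gerbes. The topological classification was supplied by Baez and Stevenson \cite{BS}, and the smooth one by Nikolaus and Waldorf \cite{NW}; the general theory of higher principal bundles is in \cite{NSS}. Holomorphic 2-bundles have since become the input to twistor constructions of higher gauge fields \cite{SW}. For them, one wants the counterpart of Grauert's theorem.

This paper proves that counterpart, together with the counterpart of the theorem of Gromov and Forstneri\v c, at every categorical level. Over a Stein manifold, the results are these.
\begin{itemize}
\item If the fibre of a higher bundle has the Runge property on convex sets, then every continuous section is homotopic to a holomorphic one, with approximation. This condition on the fibre is also necessary (Theorem~\ref{main}).
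\item For every complex Lie $n$-group, holomorphic and topological principal bundles have the same isomorphism classes (Theorem~\ref{grauert}).
\item The structure group can be reduced or lifted holomorphically whenever this can be done topologically (Theorem~\ref{change}).
\end{itemize}
The groups need not be strict, connected or reductive, and their sheaves of components need not be Lie groups.

Some special cases are classical. For gerbes with band $\C^*$, the classification follows from the exponential sequence and Cartan's Theorem~B; Brauer groups of Stein spaces are studied in \cite{BH}. When a higher group is built by extensions from ordinary Lie groups, one can try to apply the theorems of Grauert and Cartan one layer at a time. A general fibre has no such layers, and my proof uses none. L\'arusson \cite{Lar} has placed Oka theory inside the homotopy theory of simplicial presheaves, in order to study manifolds and maps between them. I know of no earlier Oka principle for general stacks.

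The overall scheme, which extends a section across convex bumps and totally real handles, is due to Henkin and Leiterer \cite{HL} and Forstneri\v c \cite{For06,For17}. That scheme needs coordinates around a whole section at once. A section of a stack is only a cocycle, with its own system of higher isomorphisms, so it comes with no such coordinates. The new step is Theorem~\ref{charts}, which constructs them. It is a version for stacks of the neighbourhood theorems of Siu \cite{Siu} and Poletsky \cite{Pol}, and it is proved by induction on the categorical level.

Throughout, the base is an ordinary Stein manifold and all atlases are finite-dimensional. I do not treat the versions of the Oka principle with parameters or with interpolation.

\part{Uncategorified Oka theory}

This part collects the classical analysis, in the form that part~\ref{two} will use.

\section{Analytic preliminaries}

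\subsection{Notation and terminology}

A \textbf{manifold} is a complex manifold. It need not be Hausdorff or second countable, and its dimension may vary between components. Stein manifolds have their usual meaning, and $X$ is always a Stein manifold. To hold \textbf{near} a set is to hold on some open neighbourhood of it.

A \textbf{Stein compact} is a compact set with a basis of Stein neighbourhoods. Compact $\OO(X)$-convex sets are examples, and the intersection of two Stein compacts in $X$ is another. I write $D_r$ for the closed ball of radius $r$ about $0$ in $\C^N$, and I identify sections of $X\times\C^N$ with $\C^N$-valued functions.

\subsection{Approximation}

A pair $(A,E)$ of compact subsets of $X$ is \textbf{admissible} if $A$ and $A\cup E$ are Stein compacts, and $E$ is a smooth totally real submanifold (possibly with boundary) equal to the closure of $E\setminus A$. I will use three published results.
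\begin{itemize}
\item[(A1)] A compact subset $T$ of a smooth totally real submanifold is a Stein compact. Every continuous function on $T$ is a uniform limit of functions holomorphic near $T$ \cite{HW}.
\item[(A2)] If $(A,E)$ is admissible, then a function continuous near $A\cup E$ and holomorphic near $A$ is a uniform limit on $A\cup E$ of functions holomorphic near $A\cup E$ \cite[Theorem 20]{FFW}.
\item[(A3)] Let $s$ be a continuous map from a Stein compact $S\subset X$ to a Hausdorff, second countable manifold $Z$. Suppose that each point of $S$ has a compact neighbourhood $T$ in $S$ on which $s$ is a uniform limit of maps holomorphic near $T$. Then the graph of $s$ is a Stein compact in $X\times Z$ \cite[Theorem 3.1]{Pol}, \cite[Theorem 32]{FFW}.
\end{itemize}

\subsection{Bumps and handles}

A compact set $B$ is a \textbf{convex bump} on a compact set $A$ if:
\begin{itemize}
\item $A$ and $A\cup B$ are Stein compacts;
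\item $A\setminus B$ and $B\setminus A$ have disjoint closures; and
\item in some holomorphic coordinates near $B$, both $B$ and $C=A\cap B$ are convex and nonempty.
\end{itemize}
The next fact is the bounded solution of the Cousin problem \cite[\S\S5.7--5.8]{For17}. Here $H^\infty$ denotes bounded holomorphic functions.
\begin{itemize}
\item[(A4)] Given a convex bump, there are arbitrarily small open sets $A'\supset A$ and $B'\supset B$, with $A'\cap B'$ in any given neighbourhood of $C$, and bounded linear operators $\alpha\colon H^\infty(A'\cap B')\to H^\infty(A')$ and $\beta\colon H^\infty(A'\cap B')\to H^\infty(B')$ such that $\alpha c-\beta c=c$ on $A'\cap B'$.
\end{itemize}
Finally, I need the standard decomposition of a Stein manifold \cite[\S\S3.10--3.11, 5.10--5.11]{For17}. Fix an open cover of $X$, and call a bump \textbf{small} if it lies in a member of the cover.
\begin{itemize}
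\item[(A5)] Let $K$ be compact and $\OO(X)$-convex, and let $U\supset K$ be open. There is a smooth strongly plurisubharmonic exhaustion $\rho$, with a discrete set of critical values not containing $0$, whose sublevel sets $X_c=\{\rho\le c\}$ satisfy $K\subset X_0\subset U$ and the following.
\begin{itemize}
\item[(a)] If $[c,c']$ contains no critical value, then $X_{c'}$ is obtained from $X_c$ by attaching finitely many small convex bumps.
\item[(b)] For each critical value $c>0$, there are numbers $0<c_1<c_2<c<c_3$ and a disc $E$ such that $(X_{c_2},E)$ is admissible. Every neighbourhood of $X_{c_2}\cup E$ contains a compact superset of $X_{c_1}$ from which finitely many small convex bumps lead to a superset of $X_{c_3}$.
\end{itemize}
\end{itemize}

\section{Sections of submersions}

\subsection{Coordinates around a section}

\begin{prop}\label{straight}
Let $\pi\colon Z\to X$ be a submersion. Let $S\subset X$ be a Stein compact, and let $K\subset S$ be compact, with $S\setminus K$ contained in a totally real submanifold. Let $s$ be a continuous section near $S$, holomorphic near $K$. Then there are an open set $\Omega\subset X\times\C^N$, a submersion $r\colon\Omega\to Z$ over $X$, and a continuous section $\lambda$ of $\Omega$ near $S$, holomorphic near $K$, with $r\circ\lambda=s$.
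\end{prop}
\begin{prf}
Cover $S$ by finitely many relatively compact open sets $U_i$ such that $s(\overline U_i)$ lies in a coordinate neighbourhood $W_i\subset Z$. Replace $Z$ by the set of points $z$ over $\bigcup U_i$ such that $z\in W_i$ whenever $\pi(z)\in\overline U_i$. This is an open, second countable neighbourhood of $s(S)$. It is Hausdorff, because two points in one fibre lie in a common $W_i$, while $\pi$ separates points in different fibres.

By (A1), the hypothesis of (A3) holds. Intersect a Stein neighbourhood of the graph of $s$ with the closed submanifold $\{(\pi(z),z)\}$ of $X\times Z$. This lets me assume that $Z$ is Stein.

Choose an embedding $\iota\colon Z\to\C^N$, and a holomorphic complement $\nu\subset Z\times\C^N$ to the image under $d\iota$ of the vertical tangent bundle. The map $\nu\to X\times\C^N$ given by $(z,v)\mapsto(\pi(z),\iota(z)+v)$ is locally biholomorphic along the zero section. It is injective on the compact set $s(S)$, so it maps a neighbourhood of that set biholomorphically onto an open set $\Omega$. Let $r$ be its inverse followed by the projection to $Z$, and let $\lambda=\iota\circ s$.
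\end{prf}

\subsection{Gluing across a bump}

The next proposition is the simplest case of the nonlinear splitting lemma in \cite[\S5.8]{For17}.

\begin{prop}\label{split}
Take $A'$ and $B'$ as in (A4), and fix $N$ and $r,\eta>0$. There is $\delta>0$ with the following property. Let $e$ be a $\C^N$-valued holomorphic map near $(A'\cap B')\times D_r$, with $|e|<\delta$ on that set. Then there are holomorphic maps $a\colon A'\to\C^N$ and $b\colon B'\to\C^N$, of norm less than $\min(r,\eta)$, such that
\[ a(x)=b(x)+e(x,b(x))\qquad\text{for }x\in A'\cap B'. \]
\end{prop}
\begin{prf}
Let $M$ bound $\alpha$ and $\beta$ on $\C^N$-valued functions, and take $M\delta<\min(r/2,\eta)$. The map $c\mapsto e(\cdot,\beta c)$ sends the closed ball of radius $\delta$ in $H^\infty(A'\cap B')^N$ to itself. By the Cauchy estimate, its Lipschitz constant is at most $2M\delta/r<1$. For its fixed point $c$, put $a=\alpha c$ and $b=\beta c$.
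\end{prf}

\part{Categorified Oka theory}\label{two}

I now allow the fibre to be a higher stack. The case of 2-bundles already needs two categorical levels, one for the fibre and one for the classifying stack, and the general case is no harder.

\section{Categorical preliminaries}

\subsection{Notation and terminology}

A \textbf{stack} is a sheaf of $\infty$-groupoids on manifolds, for the topology of open covers, in a fixed universe \cite{HTT}. Fibre products are homotopy fibre products, and surjective means effectively epimorphic. Calligraphic letters denote stacks.

Isomorphisms of sections are data. In particular, a \textbf{lift} of a section $f$ through a morphism $F$ consists of a section $\lambda$ and an isomorphism $F(\lambda)\cong f$. I glue sections, lifts and isomorphisms in only two situations:
\begin{itemize}
\item over two open sets, given an identification on their intersection; and
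\item over an increasing sequence of open sets, given an identification of each piece with the restriction of the next.
\end{itemize}
Neither requires any further coherence data.

\subsection{Smooth morphisms}

Following \cite{Sim,PY}, a morphism $\PP\to\YY$ is \textbf{$0$-smooth} if, for every manifold $M\to\YY$, the pullback $\PP_M$ is a manifold and $\PP_M\to M$ is a submersion. For $k\ge1$, it is \textbf{$k$-smooth} if every such $\PP_M$ has an \textbf{atlas}: a surjective $(k-1)$-smooth morphism $V\to\PP_M$ from a manifold, such that $V\to M$ is a submersion. A morphism is \textbf{smooth} if it is $k$-smooth for some $k$. A stack is \textbf{geometric} if its morphism to the point is smooth. For example, a 2-space in the sense of \cite{Bar} that is a complex Lie groupoid presents a geometric stack with $k=1$.

The usual induction on $k$ shows that $k$-smooth morphisms are $(k+1)$-smooth and are closed under composition and pullback. It also shows that the property may be checked on an open cover of the source, or after a surjective pullback. (For $k=0$, locality on the source is the reason for allowing non-Hausdorff manifolds.) By passing to an atlas, one sees that a smooth morphism between manifolds is a submersion, and that a smooth morphism to a manifold has a local section through every point.

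\subsection{Continuous sections}

Taking the underlying topological space of a manifold extends to a colimit-preserving functor $\YY\mapsto\YY\tp$, with values in stacks on topological spaces. It preserves surjections. A \textbf{continuous section} of $\ZZ\to X$ is a section of $\ZZ\tp$. Concretely, it is a cocycle of continuous maps to a presentation of $\ZZ$. It is \textbf{holomorphic near $K$} if it is equipped, near $K$, with an isomorphism to a holomorphic section.

\begin{prop}\label{top}
The functor $\YY\mapsto\YY\tp$ preserves every pullback of a smooth morphism.
\end{prop}
\begin{prf}
Consider $\PP\times_\YY\YY'$, with $\PP\to\YY$ being $k$-smooth. First let $\YY$ and $\YY'$ be manifolds. The claim is clear for $k=0$. For $k\ge1$, the stack $\PP$ is the colimit of the \v Cech nerve of an atlas, whose terms are $(k-1)$-smooth over $\YY$. Pullbacks commute with colimits in both categories of stacks, so induction applies.

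In general, write $\YY$ as the colimit of all manifolds $M$ over it. By the first case, the morphisms $(\PP_M)\tp\to M\tp$ form a cartesian transformation. Descent \cite[Theorem 6.1.3.9]{HTT} then gives the claim when $\YY'$ is a manifold, and taking a colimit gives it for every $\YY'$.
\end{prf}

A \textbf{homotopy} over $U\subset X$ is a continuous section over $U\times[0,1]$. Homotopies can be concatenated, once they are reparametrised to be stationary near the ends. They can also be \textbf{cut off}. Suppose that $f$ is defined on $X$, that a homotopy $h$ over $U$ starts at $f$, and that $\chi\colon X\to[0,1]$ has compact support in $U$. Then $h(x,t\chi(x))$ glues with the stationary homotopy to give a homotopy over $X$.

\subsection{Bundles}

A \textbf{bundle with fibre $\YY$} is a morphism $\ZZ\to X$ that is locally isomorphic to a projection $U\times\YY\to U$. It is smooth if $\YY$ is geometric.

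A \textbf{complex Lie higher group} is a group object $\GG$ in stacks whose underlying stack is geometric. This includes complex Lie $n$-groups for every finite $n$. A \textbf{principal $\GG$-bundle} is a morphism to the classifying stack $\BB\GG$ \cite{NSS}; for a 2-group, its local data are the 2-transitions of \cite{Bar}. The surjection from the point to $\BB\GG$ is smooth, so $\BB\GG$ is geometric. By Proposition~\ref{top}, $(\BB\GG)\tp=\BB(\GG\tp)$. Continuous maps to $\BB\GG$ are therefore topological principal bundles.

\begin{prop}\label{covhom}
Homotopic continuous maps $X\to\BB\GG$ give isomorphic topological bundles.
\end{prop}
\begin{prf}
The classical covering homotopy argument applies. Let $P$ be a bundle over $X\times[0,1]$. Given trivialisations over $U\times[0,b)$ and $U\times(a,1]$, choose $b'\in(a,b)$. Extend their transition function from $U\times(a,b')$ to $U\times(a,1]$ by precomposing with $t\mapsto\min(t,b')$, and use it to correct the second trivialisation. The two now glue. By compactness of $[0,1]$, there is thus a cover of $X$ by open sets $U_i$ with $P$ trivial over each $U_i\times[0,1]$.

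Take a countable, locally finite partition of unity $u_i$ subordinate to such a cover, and put $r_i(x,t)=(x,\max(0,t-u_i(x)))$. The trivialisation gives an isomorphism $P\cong r_i^*P$ that is the identity away from the support of $u_i$. The composites of these isomorphisms stabilise over each relatively compact open set. In the limit, they identify $P$ with its pullback along $(x,t)\mapsto(x,0)$.
\end{prf}

\section{Charts}

Let $\ZZ\to X$ be smooth. A \textbf{chart} is a smooth morphism $F\colon\Omega\to\ZZ$ over $X$, where $\Omega$ is open in some $X\times\C^N$. A \textbf{presentation} of a section $f$ over a compact set $S$ is a chart together with a lift $\lambda$ of $f$ near $S$. If the lift is holomorphic, then a translation makes $\lambda=0$, and I say that the chart is \textbf{centred} at $f$ over $S$.

\subsection{Patching two charts}

Two charts around the same section become isomorphic once enough idle coordinates are added. The block matrix that shows this is the familiar one from Schanuel's lemma. The two enlarged charts can then be glued as manifolds, with no approximation of the section.

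\begin{prop}\label{patch}
Let $A$ and $B$ be compact, let $S=A\cup B$ be a Stein compact, and put $C=A\cap B$. Let a section $f$ near $S$ have presentations $(F_A,\lambda_A)$ over $A$ and $(F_B,\lambda_B)$ over $B$, with $F_A$ and $F_B$ both $j$-smooth. Suppose that the resulting section of $\PP=\Omega_A\times_\ZZ\Omega_B$ has a presentation over $C$. Assume one of the following.
\begin{itemize}
\item[(h)] $C$ is a Stein compact, and $f$ and all three lifts are holomorphic.
\item[(r)] There is a compact $K\subset A\setminus B$ such that $S\setminus K$ lies in a totally real submanifold, and $f$ and its lift $\lambda_A$ are holomorphic near $K$.
\end{itemize}
Then $f$ has a presentation over $S$ with a $j$-smooth chart. Its lift is holomorphic in case (h), and holomorphic near $K$ in case (r).
\end{prop}
\begin{prf}
Say that $\Omega_A\subset X\times\C^a$ and $\Omega_B\subset X\times\C^b$, and that the third presentation has domain $P\subset X\times\C^c$ and lift $\mu$. The projections $\pi_A\colon P\to\Omega_A$ and $\pi_B\colon P\to\Omega_B$ are smooth, hence submersions. They carry $\mu$ to $\lambda_A$ and $\lambda_B$. There is an isomorphism $\theta\colon F_A\pi_A\cong F_B\pi_B$ which, along $\mu$, is the one given by the two lifts of $f$.

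In case (h), centre all three charts and put $\tilde\mu=0$. In case (r), choose a continuous map $\tilde\mu\colon X\to\C^c$ that equals $\mu$ near $C$ and vanishes near $K$.

Let $J_A(x)$ be the fibre derivative of $\pi_A$ at $(x,\mu(x))$, a surjective $a\times c$ matrix. There is a matrix $R_A$, holomorphic near $C$, such that $J_AR_A$ is invertible on $C$. In case (h), take a holomorphic right inverse, by Cartan's Theorem~B. In case (r), approximate a continuous right inverse, by (A1). Choose $R_B$ in the same way. On the part of $P\times\C^a\times\C^b$ lying over a neighbourhood of $C$, define
\begin{align*}
\Phi_A(x,w,u,v)&=\bigl(\pi_A(x,w),\ w+R_A(x)u,\ v\bigr)\in\Omega_A\times\C^{c+b},\\
\Phi_B(x,w,u,v)&=\bigl(\pi_B(x,w),\ w+R_B(x)v,\ u\bigr)\in\Omega_B\times\C^{c+a}.
\end{align*}
Along the graph of $(\mu,0,0)$ over $C$, the fibre derivative of $\Phi_A$ is
\[ (\dot w,\dot u,\dot v)\longmapsto(J_A\dot w,\ \dot w+R_A\dot u,\ \dot v). \]
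This is injective because $J_AR_A$ is invertible, and the dimensions agree. The same holds for $\Phi_B$. Both maps lie over $X$, so they are injective on this compact graph. Hence both are open embeddings on some neighbourhood $W$ of it.

Choose open sets $U_A\supset A$ and $U_B\supset B$ on which $\lambda_A$ and $\lambda_B$ are defined. Make $U_A\cap U_B$ so close to $C$ that, over it, $\tilde\mu=\mu$ and the graph of $(\mu,0,0)$ lies in $W$. Glue the part of $\Omega_A\times\C^{c+b}$ over $U_A$ to the part of $\Omega_B\times\C^{c+a}$ over $U_B$, along the part of $W$ over $U_A\cap U_B$. The result is a manifold $Z$ with a submersion to $X$.

The morphisms $F_A$ and $F_B$, extended so as to ignore the added coordinates, glue by means of $\theta$ to a morphism $Z\to\ZZ$. It is $j$-smooth, because it is so on each of the two open pieces. The sections $(\lambda_A,\tilde\mu,0)$ and $(\lambda_B,\tilde\mu,0)$ glue to a section $s$ of $Z$. By the description of $\theta$ along $\mu$, their isomorphisms with $f$ glue too. So $s$ is a lift of $f$, holomorphic where required. Now apply Proposition~\ref{straight} to $s$, taking $K=S$ in case (h).
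\end{prf}

\subsection{Existence of charts}

The fibre product $\PP$ above lies one categorical level below $\ZZ$. This drives an induction.

\begin{thm}\label{charts}
Let $\ZZ\to X$ be a smooth morphism of stacks.
\begin{enumerate}
\item A holomorphic section near a Stein compact has a presentation over it with a holomorphic lift.
\item A continuous section near a compact subset of a totally real submanifold has a presentation over that subset.
\item If $(A,E)$ is admissible, then a continuous section near $A\cup E$ that is holomorphic near $A$ has a presentation over $A\cup E$, with a lift that is holomorphic near $A$.
\end{enumerate}
\end{thm}
\begin{prf}
Let $\ZZ\to X$ be $k$-smooth. I prove 1 and 2 together by induction on $k$. For $k=0$, they follow from Proposition~\ref{straight}. For $k\ge1$, I will find a chart that is $(k-1)$-smooth. Call a compact set \emph{good} if the given section has such a presentation over it, with a holomorphic lift in case 1.

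Let $S$ be the compact set in question. Near each point of $S$, the section lifts to an atlas, and the atlas is locally an open subset of some $X\times\C^N$. So all sufficiently small compact subsets of $S$ are good.

Embed $X$ as a closed submanifold of a Euclidean space. For each compact rectangular box $Q$, the set $S\cap Q$ is a Stein compact. Cut $Q$ into halves $Q'$ and $Q''$, and suppose that $S\cap Q'$ and $S\cap Q''$ are good. The fibre product of their charts is $(k-1)$-smooth over $X$. By induction, its section has a presentation over $S\cap Q'\cap Q''$; in case 2, this uses Proposition~\ref{top} to form the continuous section. Proposition~\ref{patch} now shows that $S\cap Q$ is good. (Use case (h) for 1, and case (r) with $K$ empty for 2.) If $S$ were not good, repeated bisection would give arbitrarily small subsets that are not good. This proves 1 and 2.

For 3, put $S=A\cup E$. Choose a Stein compact neighbourhood $L$ of $A$ near which the section is holomorphic. Statement 1 gives a presentation over $S\cap L$. Statement 2 gives one over $S\setminus\operatorname{int}L$, and also one for the fibre product over the intersection of these two sets. Apply case (r) of Proposition~\ref{patch} with $K=A$.
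\end{prf}

\subsection{Change of charts}

A \textbf{family} through a holomorphic section $f$ over $K$ is a morphism $G\colon\Omega'\to\ZZ$ over $X$, where $\Omega'$ is a neighbourhood of $K\times\{0\}$ in some $X\times\C^{N'}$, together with an isomorphism $G(0)\cong f$ near $K$. Unlike a chart, it need not be smooth.

\begin{prop}\label{factor}
Let $K$ be a Stein compact, let $F\colon\Omega\to\ZZ$ be a chart centred at $f$ over $K$, and let $G\colon\Omega'\to\ZZ$ be a family through $f$ over $K$. Near $K\times\{0\}$, there are a holomorphic map $\phi\colon\Omega'\to\Omega$ over $X$, preserving zero sections, and an isomorphism $F\phi\cong G$ extending the given one along the zero section.
\end{prop}
\begin{prf}
The stack $\Omega'\times_\ZZ\Omega$ is smooth over $\Omega'$, hence over $X$, and has a holomorphic section near $K$. Take a centred chart for it, with domain $P$. Then $\pi\colon P\to\Omega'$ is a submersion that preserves zero sections. Let $R$ be a holomorphic right inverse of its fibre derivative along the zero section near $K$. The map $(x,w)\mapsto\pi(x,R(x)w)$ is biholomorphic near $K\times\{0\}$. So $\pi$ has a section there that preserves zero sections. Composing it with $P\to\Omega'\times_\ZZ\Omega$ gives both $\phi$ and the isomorphism.
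\end{prf}

\section{The Oka principle for sections}

\subsection{Oka stacks}

Let $f$ be holomorphic near a Stein compact $K$. A class of holomorphic sections \textbf{approximates} $f$ on $K$ if, for every chart $F$ centred at $f$ and every $\epsilon>0$, some member is isomorphic near $K$ to $F(\xi)$, with $\xi$ holomorphic and $|\xi|<\epsilon$ on $K$. By Proposition~\ref{factor}, it suffices to find members of the form $G(\xi)$, with $\xi$ arbitrarily small, for any one family $G$ through $f$. When $\ZZ$ is a Hausdorff manifold, this is uniform approximation.

An \textbf{Oka stack} is a geometric stack $\YY$ with the following Runge property. For every $m$ and every compact convex $K\subset\C^m$, every holomorphic map from a neighbourhood of $K$ to $\YY$ is approximated on $K$ by holomorphic maps $\C^m\to\YY$. (Maps are regarded here as sections of $\C^m\times\YY$.) For manifolds, this is the convex approximation property of \cite{For06}.

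\subsection{Deformations}

Let $f$ be a continuous section over $X$, holomorphic near a Stein compact $K$, and let $F$ be a chart centred at $f$ over $K$. An \textbf{$\epsilon$-deformation} of $f$ is a homotopy over $X$, from $f$ to a section $f'$ holomorphic near $K$, together with a lift $\xi$ of the homotopy through $F$ near $K\times[0,1]$. I require that $\xi_0$ be the centred lift of $f$, that $\xi_1$ be a holomorphic lift of $f'$, and that $|\xi|<\epsilon$ on $K\times[0,1]$.

I will use two remarks freely. First, $F$ may be recentred at $\xi_1$, and an $\epsilon$-deformation followed by a sufficiently small deformation in the recentred chart is again an $\epsilon$-deformation. Second, a homotopy that is sufficiently small in some family through $f$ is small in $F$, by Proposition~\ref{factor}. In particular, I may work in a chart over a larger set than $K$.

Keep $f$, $K$, $F$ and $\epsilon$ fixed in the next three propositions.

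\begin{prop}\label{handle}
Let $(A,E)$ be admissible, with $K\subset A$ and $f$ holomorphic near $A$. Then $f$ has an $\epsilon$-deformation to a section holomorphic near $A\cup E$.
\end{prop}
\begin{prf}
Take a presentation $(G,\lambda)$ over $A\cup E$ from statement 3 of Theorem~\ref{charts}. By (A2), choose $\lambda'$ holomorphic near $A\cup E$ and uniformly close to $\lambda$ on that set. The homotopy $G(\lambda+t(\lambda'-\lambda))$ is defined near $A\cup E$. Over $K$, it is small in the family $w\mapsto G(\lambda+w)$. Cut it off outside a neighbourhood of $A\cup E$.
\end{prf}

This step needed no hypothesis on the fibre. The next step uses the Runge property.

\begin{prop}\label{bump}
Let $B$ be a convex bump on $A$, with $K\subset A$ and $f$ holomorphic near $A$. Suppose that, over a neighbourhood of $B$, the stack $\ZZ$ is a product with an Oka stack $\YY$. Then $f$ has an $\epsilon$-deformation to a section holomorphic near $A\cup B$.
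\end{prop}
\begin{prf}
By Theorem~\ref{charts} and the second remark, I may assume that $F$ is a chart over $A$. Fix $r>0$ with $A\times D_r$ in its domain. Identify a neighbourhood of $B$ with an open subset of $\C^m$, and use the product structure to regard sections there as maps to $\YY$. Choose a compact convex neighbourhood $C'$ of $C=A\cap B$ in this coordinate neighbourhood, with $F$ defined near $C'\times D_r$. Choose $A'$ and $B'$ as in (A4), with $B'$ in the coordinate neighbourhood, $A'\cap B'\subset C'$, and $A'\times D_r$ in the domain of $F$. Take $\delta$ from Proposition~\ref{split}, with $\eta=\epsilon$.

Now $F$ is a map to $\YY$ near the convex set $C'\times D_r\subset\C^{m+N}$. Since $F$ is smooth, $(x,w,v)\mapsto(x,w,F(x,w+v))$ is a chart of $\C^{m+N}\times\YY$ centred at this map. The Runge property therefore gives $G\colon\C^{m+N}\to\YY$ and an isomorphism
\[ G(x,w)\cong F\bigl(x,\ w+e(x,w)\bigr)\qquad\text{near }C'\times D_r, \]
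where $e$ is holomorphic and $|e|<\delta$ on $C'\times D_r$. With $a$ and $b$ from Proposition~\ref{split}, this gives $G(b)\cong F(a)$ over $A'\cap B'$. So $F(a)$ and $G(b)$ glue to a holomorphic section $g$ over $A'\cup B'$.

It remains to join $f$ to $g$. Cutting off the homotopy $F(ta)$ gives an $\epsilon$-deformation from $f$ to a section $f_1$, with an isomorphism $f_1\cong g$ over an open set $O\supset A$. Choose a convex open set $U$ with $B\subset U\subset B'$, and a compact convex neighbourhood $C''\subset O\cap U$ of $C$. Choose open sets $A\subset U_A\subset O$ and $B\subset U_B\subset U$, with $U_A\cap U_B\subset C''$. Let $p_t\colon U_B\to U$ be the linear homotopy from the inclusion to the nearest-point projection onto $C''$.

Deform each of $f_1$ and $g$ by leaving it fixed over $U_A$ and precomposing it with $p_t$ over $U_B$. These prescriptions agree on $U_A\cap U_B$, where $p_t$ is the identity. The two final sections are isomorphic, because both are built from the restrictions to $O$. Hence $f_1$ is homotopic to $g$ near $A\cup B$, by a homotopy stationary near $A$. Cut this off and append it to the first deformation.
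\end{prf}

\begin{prop}\label{compact}
Let $\ZZ\to X$ be a bundle whose fibre is an Oka stack, and let $K$ be $\OO(X)$-convex. For every compact $L\supset K$, the section $f$ has an $\epsilon$-deformation to a section holomorphic near $L$.
\end{prop}
\begin{prf}
Apply (A5) to a trivialising cover and an open set $U\supset K$ on which $f$ is holomorphic. Call a compact superset of $K$ \emph{reached} if some $\epsilon$-deformation ends at a section holomorphic near it. By Propositions~\ref{handle} and~\ref{bump} and the first remark, a reached set remains reached when an admissible $E$ or a small convex bump is attached.

Let $c$ be the supremum of the levels whose sublevel sets are reached. Then $c>0$. If $c$ is finite and regular, (A5a) leads past it. If it is critical, then $X_{c_2}$ is reached, so $X_{c_2}\cup E$ is reached, and (A5b) leads to $X_{c_3}$. Therefore $c=\infty$.
\end{prf}

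\subsection{Passing to the limit}

The charts over larger and larger sets may have unbounded dimension. Proposition~\ref{factor} still lets me measure all later steps in each earlier chart. This gives the main theorem.

\begin{thm}\label{main}
Let $X$ be a Stein manifold, and let $\ZZ\to X$ be a bundle whose fibre is an Oka stack. Let $f$ be a continuous section, holomorphic near a compact $\OO(X)$-convex set $K$, possibly empty. Then, for every chart centred at $f$ over $K$ and every $\epsilon>0$, there is an $\epsilon$-deformation from $f$ to a section that is holomorphic on all of $X$.

Conversely, a geometric stack $\YY$ is an Oka stack if this conclusion holds for all the products $\C^m\times\YY\to\C^m$.
\end{thm}
\begin{prf}
Choose an exhaustion by compact $\OO(X)$-convex sets $K_j$, with interiors $U_j$, such that $K\subset U_0$ and $K_j\subset U_{j+1}$. Take $K_0$ so close to $K$ that the given chart $F_0$ is centred at $f_0=f$ over $K_0$. Choose $r_0<\epsilon$ with $K_0\times D_{r_0}$ in its domain.

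Suppose that $f_j$, a chart $F_j$ centred at $f_j$ over $K_j$, and a radius $r_j$ have been chosen. Proposition~\ref{compact} gives an $r_j$-deformation $h_j$, with lift $\xi^j$, to a section $f_{j+1}$ holomorphic near $K_{j+1}$. Choose a chart $F_{j+1}$ centred at $f_{j+1}$ over $K_{j+1}$. Apply Proposition~\ref{factor} to $F_j$ recentred at $\xi^j_1$. This gives, near $K_j\times\{0\}$, a map $\phi_j$ and an isomorphism $F_j\phi_j\cong F_{j+1}$ that carry the centred lift of $f_{j+1}$ to the lift $\xi^j_1$. Now take $r_{j+1}$ so small that:
\begin{itemize}
\item $K_{j+1}\times D_{r_{j+1}}$ lies in the domain of $F_{j+1}$;
\item $\phi_j$ and its isomorphism are defined near $K_j\times D_{r_{j+1}}$, and $\phi_j$ maps this set into $K_j\times\operatorname{int}D_{r_j}$; and
\item for $i\le j$ and $x\in K_i$, the image of $\{x\}\times D_{r_{j+1}}$ under $\phi_i\cdots\phi_j$ has diameter less than $2^{-j}$.
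\end{itemize}

Concatenate the $h_j$, with $h_j$ occupying the interval $[j,j+1]$, to get a continuous section $h$ over $X\times[0,\infty)$. For $j\ge i$, the map $\phi_i\cdots\phi_{j-1}(\xi^j)$ lifts $h_j$ through $F_i$ over $U_i$. These lifts match at the ends of their intervals, so they form a lift $\ell_i$ of $h$ over $U_i\times[i,\infty)$. Moreover, $\ell_i=\phi_i(\ell_{i+1})$ as lifts, wherever both are defined.

By the third condition, $\ell_i(x,t)$ converges uniformly as $t\to\infty$. Its limit $\ell_i(x,\infty)$ takes values in $D_{r_i}$, and it is holomorphic, since $\ell_i$ is holomorphic at integer times. Glue $h$ over $U_i\times[0,\infty)$ to $F_i(\ell_i)$ over $U_i\times(i,\infty]$, to get a section over $U_i\times[0,\infty]$. The isomorphism $F_i\phi_i\cong F_{i+1}$ identifies it with the restriction of the next such section. These sections therefore glue to a homotopy over $X$, parametrised by $[0,\infty]$. At time $\infty$, the pieces and their identifications are holomorphic. The lift $\ell_0$ makes this homotopy an $\epsilon$-deformation.

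For the converse, take a map to $\YY$ that is holomorphic near a compact convex set $K$. Extend it continuously to $\C^m$ by precomposing with the projection onto a small compact convex neighbourhood of $K$. The conclusion of the theorem then supplies the required approximations.
\end{prf}

\section{Principal bundles}

Fix a complex Lie higher group $\GG$. I will apply Theorem~\ref{main} twice, first with fibre $\GG$ and then with fibre $\BB\GG$.

\subsection{Higher groups are Oka stacks}

I need a substitute for the exponential map. Poincar\'e's construction of entire functions from a repelling fixed point provides one.

\begin{prop}\label{exp}
There is a holomorphic map $\exp\colon\C^N\to\GG$, for some $N$, that takes $0$ to the unit and is smooth near $0$.
\end{prop}
\begin{prf}
Choose a smooth map $q\colon\Omega\to\GG$, with $\Omega$ a neighbourhood of $0$ in $\C^N$ and $q(0)\cong1$. Lifts through $q$ of the map $(u,v)\mapsto q(u)q(v)$ are the sections of a smooth morphism $\PP\to\Omega\times\Omega$. The unit isomorphisms give the lift $u$ over the axis $v=0$, and the lift $v$ over the axis $u=0$. These agree at the origin, by coherence of the unit.

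Choose a point of an atlas of $\PP$ above this common value. Identify a neighbourhood of it with a neighbourhood of $0$ in $\Omega\times\Omega\times\C^c$. Since the atlas is smooth, the two sections lift locally through this point, to maps $\sigma_1(u)$ and $\sigma_2(v)$ with values in $\C^c$ that vanish at $0$. The section $\sigma_1(u)+\sigma_2(v)$ extends both. It gives a holomorphic germ $\psi$ with
\[ q(u)q(v)\cong q(\psi(u,v)),\qquad \psi(u,0)=u,\qquad \psi(0,v)=v. \]

The germ $u\mapsto\psi(u,u)$ has derivative twice the identity at $0$. By Poincar\'e's linearisation theorem, it is conjugate to $u\mapsto2u$. After a change of coordinates, I therefore have $q(2u)\cong q(u)^2$ on a ball about $0$. Let $q_j(u)$ be the result of squaring $q(2^{-j}u)$ a total of $j$ times. The $q_j$ are defined on balls that exhaust $\C^N$, and each is isomorphic to the restriction of the next. Glue them to get $\exp$.
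\end{prf}

\begin{prop}\label{GOka}
The stack $\GG$ is an Oka stack.
\end{prop}
\begin{prf}
Let $f$ be holomorphic near a compact convex set $K$, which I may assume contains $0$. For any $g$ holomorphic near $K$, the map $(z,w)\mapsto(z,g(z)\exp(w))$, with $w$ small, is a chart centred at $g$. Indeed, multiplication by $g$ is an automorphism of the product bundle.

Put $f_t(z)=f(tz)$. For $t\in[0,1]$, the map $(z,\tau)\mapsto f((t+\tau)z)$, with $\tau\in\C$ small, is a family through $f_t$. By Proposition~\ref{factor}, each $f_{t'}$ with $t'$ close to $t$ is isomorphic near $K$ to $f_t\exp(\xi)$, for some holomorphic $\xi$. Since $[0,1]$ is connected,
\[ f\cong f(0)\,\exp(\xi_1)^{\pm1}\cdots\exp(\xi_l)^{\pm1}\qquad\text{near }K, \]
for finitely many holomorphic maps $\xi_i$. Replacing each $\xi_i$ by $\xi_i+w_i$ gives a family through $f$. Replacing each $\xi_i$ by a polynomial approximation gives a map defined on all of $\C^m$ that is arbitrarily small in this family.
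\end{prf}

\subsection{Classification}

\begin{prop}\label{inj}
Two holomorphic principal $\GG$-bundles over a Stein manifold are holomorphically isomorphic if they are topologically isomorphic.
\end{prop}
\begin{prf}
Their stack of isomorphisms is $X\times_{X\times\BB\GG}X$, which is a bundle with fibre $\GG$. Each section $X\to X\times\BB\GG$ is smooth, being locally a pullback of the morphism from the point to $\BB\GG$. So by Proposition~\ref{top}, the continuous sections of this bundle are the topological isomorphisms. Apply Proposition~\ref{GOka} and Theorem~\ref{main}.
\end{prf}

With Proposition~\ref{covhom}, this shows that every holomorphic principal $\GG$-bundle over a contractible Stein manifold is trivial.

\begin{prop}\label{quot}
If $\GG$ acts on an Oka stack $\YY$, then the quotient stack $\YY/\GG$ is an Oka stack. In particular, $\BB\GG$ is an Oka stack.
\end{prop}
\begin{prf}
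The morphism $\YY\to\YY/\GG$ is a principal bundle. It is thus smooth and surjective, so $\YY/\GG$ is geometric. Let $f$ be a map to $\YY/\GG$ near a compact convex set. The pullback of this principal bundle along $f$ is trivial on a convex open neighbourhood, so $f$ lifts to $\YY$. Approximate the lift by entire maps in a centred chart. The image of that chart in $\YY/\GG$ is a family through $f$, so the images of the entire maps approximate $f$. For the last claim, take $\YY$ to be a point.
\end{prf}

Now let a topological principal bundle over $X$ be given. It is a continuous section of $X\times\BB\GG$, so Theorem~\ref{main} deforms it to a holomorphic one. By Proposition~\ref{covhom}, its topological isomorphism class does not change. Together with Proposition~\ref{inj}, this proves the categorification of Grauert's theorem.

\begin{thm}\label{grauert}
For every complex Lie higher group $\GG$ and every Stein manifold $X$, the forgetful map is a bijection from isomorphism classes of holomorphic principal $\GG$-bundles over $X$ to isomorphism classes of topological principal $\GG$-bundles over $X$.
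\end{thm}

\part{Examples}

\section{Ordinary bundles}

When the fibre is a Hausdorff manifold, Theorem~\ref{main} is the basic Oka principle with approximation for fibre bundles \cite{For17}. It includes the elliptic fibres of \cite{Gro}. When $\GG$ is a complex Lie group, Theorem~\ref{grauert} is the theorem of \cite{Gra}. Already at the next level, the fibre may be an orbifold, a non-Hausdorff manifold, or the holonomy groupoid of a holomorphic foliation. In each case, the only thing to check is the Runge property.

\section{Change of structure group}

Let $\GG'\to\GG$ be any homomorphism of complex Lie higher groups. A \textbf{$\GG'$-structure} on a principal $\GG$-bundle is a lift of its classifying morphism to $\BB\GG'$. Reductions to a subgroup are examples. So are lifts to an extension by $\BB\C^*$, of which holomorphic string structures are the model case.

The fibre of $\BB\GG'\to\BB\GG$ is $\GG/\GG'$, which is an Oka stack by Propositions~\ref{GOka} and~\ref{quot}. In particular, this morphism is smooth. Its pullback to $X$ is a bundle with Oka fibre, and by Proposition~\ref{top} its continuous sections are the topological $\GG'$-structures. Theorem~\ref{main} gives the following.

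\begin{thm}\label{change}
On a holomorphic principal $\GG$-bundle over a Stein manifold, every topological $\GG'$-structure is homotopic to a holomorphic one.
\end{thm}

\section{Gerbes}

A crossed module $d\colon H\to D$ of complex Lie groups defines a strict 2-group $\GG$. I place no condition on the image of $d$. As in \cite{Bar}, a principal $\GG$-2-bundle, or $\GG$-gerbe, is described on an open cover by maps $\lambda_{ij}\colon U_{ij}\to D$ and $g_{ijk}\colon U_{ijk}\to H$ such that
\[ \lambda_{ij}\lambda_{jk}=d(g_{ijk})\lambda_{ik},\qquad g_{ijk}\,g_{ikl}=\lambda_{ij}(g_{jkl})\,g_{ijl}. \]
Such data, up to refinement and coboundaries, form the nonabelian cohomology set $\check H^1(X,\GG)$, in a holomorphic and a continuous version.

Baez and Stevenson \cite{BS} prove that the continuous version is in bijection with $[X,B|\GG|]$ whenever the topological 2-group is well pointed and the paracompact Hausdorff base admits good covers. Here $|\GG|$ is the topological group obtained by realising the nerve of $\GG$. Both hypotheses hold in the present case, so Theorem~\ref{grauert} completes the classification.

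\begin{thm}
For every crossed module of complex Lie groups, with 2-group $\GG$, and every Stein manifold $X$,
\[ \check H^1_{\mathrm{hol}}(X,\GG)\;\cong\;\check H^1_{\mathrm{cont}}(X,\GG)\;\cong\;[X,B|\GG|]. \]
\end{thm}

Theorem~\ref{change}, applied to $D\to\GG$, adds a statement about individual gerbes. A holomorphic cocycle is equivalent to one with all $g_{ijk}=1$ if and only if this is so continuously. For the automorphism 2-group of a connected complex Lie group, this says that a holomorphic nonabelian gerbe over a Stein manifold has a global holomorphic object exactly when it has a continuous one.

\part*{Letters used}

\begin{tabular}{ll}
Letter & Meaning\\ \hline
$X$ & Stein base manifold\\
$A,B,C$ & two compact sets and their intersection\\
$D_r$ & closed ball in a Euclidean fibre\\
$E$ & totally real handle\\
$K,L,S$ & compact subsets of $X$\\
$F,G$ & charts and families\\
$\Omega,P$ & domains of charts\\
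$\GG,\BB\GG$ & higher group and its classifying stack\\
$\PP,\YY,\ZZ$ & stacks, usually a fibre product, a fibre and a total space\\
$f,g,h$ & sections and homotopies\\
$\lambda,\mu,\xi,\ell$ & lifts through charts\\
$\phi$ & change of chart
\end{tabular}

\begin{thebibliography}{For17}

\bibitem[Bar]{Bar} T.~Bartels. \textsl{Higher gauge theory I: 2-bundles}. arXiv:math/0410328.

\bibitem[BH]{BH} O.~Benoist and J.~Hotchkiss. \textsl{The Brauer group of a Stein algebra}. arXiv:2602.21024.

\bibitem[BS]{BS} J.~C. Baez and D.~Stevenson. \textsl{The classifying space of a topological 2-group}. In \emph{Algebraic Topology}, Abel Symposia 4, 1--31. Springer, 2009.

\bibitem[Car]{Car} H.~Cartan. \textsl{Espaces fibr\'es analytiques}. In \emph{Symposium Internacional de Topolog\'ia Algebraica}, 97--121. Mexico, 1958.

\bibitem[FFW]{FFW} J.~E. Forn\ae ss, F.~Forstneri\v c and E.~F. Wold. \textsl{Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan}. In \emph{Advancements in Complex Analysis}, 133--192. Springer, 2020.

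\bibitem[For06]{For06} F.~Forstneri\v c. \textsl{Runge approximation on convex sets implies the Oka property}. \emph{Ann. of Math.} 163:689--707, 2006.

\bibitem[For17]{For17} F.~Forstneri\v c. \emph{Stein Manifolds and Holomorphic Mappings}. Springer, 2nd edition, 2017.

\bibitem[Gra]{Gra} H.~Grauert. \textsl{Analytische Faserungen \"uber holomorph-vollst\"andigen R\"aumen}. \emph{Math. Ann.} 135:263--273, 1958.

\bibitem[Gro]{Gro} M.~Gromov. \textsl{Oka's principle for holomorphic sections of elliptic bundles}. \emph{J. Amer. Math. Soc.} 2:851--897, 1989.

\bibitem[HL]{HL} G.~Henkin and J.~Leiterer. \textsl{The Oka--Grauert principle without induction over the base dimension}. \emph{Math. Ann.} 311:71--93, 1998.

\bibitem[HTT]{HTT} J.~Lurie. \emph{Higher Topos Theory}. Princeton University Press, 2009.

\bibitem[HW]{HW} F.~R. Harvey and R.~O. Wells, Jr. \textsl{Holomorphic approximation and hyperfunction theory on a $C^1$ totally real submanifold of a complex manifold}. \emph{Math. Ann.} 197:287--318, 1972.

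\bibitem[L\'ar]{Lar} F.~L\'arusson. \textsl{Model structures and the Oka principle}. \emph{J. Pure Appl. Algebra} 192:203--223, 2004.

\bibitem[NSS]{NSS} T.~Nikolaus, U.~Schreiber and D.~Stevenson. \textsl{Principal $\infty$-bundles: general theory}. \emph{J. Homotopy Relat. Struct.} 10:749--801, 2015.

\bibitem[NW]{NW} T.~Nikolaus and K.~Waldorf. \textsl{Four equivalent versions of nonabelian gerbes}. \emph{Pacific J. Math.} 264:355--420, 2013.

\bibitem[Pol]{Pol} E.~A. Poletsky. \textsl{Stein neighborhoods of graphs of holomorphic mappings}. \emph{J. Reine Angew. Math.} 684:187--198, 2013.

\bibitem[PY]{PY} M.~Porta and T.~Y. Yu. \textsl{Higher analytic stacks and GAGA theorems}. \emph{Adv. Math.} 302:351--409, 2016.

\bibitem[Sim]{Sim} C.~Simpson. \textsl{Algebraic (geometric) $n$-stacks}. arXiv:alg-geom/9609014.

\bibitem[Siu]{Siu} Y.-T. Siu. \textsl{Every Stein subvariety admits a Stein neighborhood}. \emph{Invent. Math.} 38:89--100, 1976.

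\bibitem[SW]{SW} C.~S\"amann and M.~Wolf. \textsl{Non-abelian tensor multiplet equations from twistor space}. \emph{Comm. Math. Phys.} 328:527--544, 2014.

\end{thebibliography}
\end{document}
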